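\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\dv}{\operatorname{div}}

\title{\textbf{Time-periodic laws for nearest-neighbor particle systems\\ via local phases}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study collective oscillations in continuous-time interacting particle systems on $\Z^d$.
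Scaling arguments suggest that such oscillations can survive noise when $d\geq3$, but the known lattice
examples need a continuum of local states or interactions of infinite range. For every $d\geq3$, we construct
systems with finitely many local states, nearest-neighbor interaction and strictly positive rates whose law is a
wave train with prescribed wave vector and frequency. In particular, the law can be translation invariant and
periodic in time. Each site carries a phase and a complement, chosen so that phases enter only through
differences and a discrete conservation law holds exactly. This law removes the pinning that a finite set of
phases would otherwise cause. The wave trains are stable under local perturbations. The same coordinates
yield a nearest-neighbor Hamiltonian with finitely many states that has quasi-periodic Gibbs measures at all low temperatures.
\end{abstract}

\section{Introduction}

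A chemical oscillator keeps time although each reaction event inside it is random. No finite Markovian model can do this
forever, since the law of a finite Markov chain in continuous time converges. An oscillation that persists must be a
collective property of infinitely many components, which correct each other's phase errors faster than noise creates them.
Whether local interactions between finite components can achieve this is a basic question about
spatially extended stochastic systems.

The usual setting is a finite set $S$, the configuration space $\Omega=S^{\Z^d}$, and a generator
\begin{equation}\label{e:gen}
\mathscr{L}f(u)=\sum_{x\in\Z^d}\sum_{s\in S}c_x(u,s)\big(f(u^{x,s})-f(u)\big),
\end{equation}
where $u^{x,s}$ is $u$ with the state at $x$ replaced by $s$. The rates are translation invariant,
$c_x(u,s)=c_0(\tau_xu,s)$ with $(\tau_yu)_x=u_{x+y}$. We write $P_t$ for the associated Markov semigroup \cite{liggett}.
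The system has a \emph{periodic law} if $t\mapsto\mu P_t$ is periodic and not constant for some probability measure $\mu$.
The problem that we address is the following.
\begin{quote}
\emph{Is there a system \eqref{e:gen} with rates of finite range that has a periodic law?}
\end{quote}
We refer to \cite{swart} for a discussion. For $d=1$ the answer is negative, by theorems of Mountford \cite{mountford} and of
Ram\'irez and Varadhan \cite{rv}. For $d\geq3$, a positive answer was predicted in \cite{gmsb} and is supported by simulations
such as \cite{avni}. Maes and Shlosman \cite{ms} obtained rotating states for the driven XY model, a system of diffusions on the circle,
and conjectured them for driven clock models. The closest rigorous result is due to Jahnel and K\"ulske \cite{jk}. They discretize
the XY model as in \cite{eko} and construct a periodic law with finite $S$ in $d\geq 3$. Their rates involve conditional probabilities
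of the discretized model and depend on infinitely many sites. Long-range examples in $d=1,2$ are given in \cite{kj}.
To our knowledge, no example of finite range was known in any dimension.

The difficulty can be seen in a formal equation for the local phase $\theta_x$ of the oscillation,
\begin{equation}\label{e:phase}
\rmd\theta_x=\big(-\omega+(\Delta\theta)_x+g_x(\theta)\big)\rmd t+\sqrt2\,\rmd B_x,
\end{equation}
with the discrete Laplacian $\Delta$ and independent Brownian motions $B_x$. There are three cases.
\begin{itemize}
\item[(i)] If $g=0$, the variance of $\theta_x$ is comparable to $\int_0^t(1+r)^{-d/2}\rmd r$. It stays bounded exactly when $d\geq3$,
and then $\rme^{\rmi\theta_x}$ keeps rotating on average.
\item[(ii)] If $g$ depends only on differences $\theta_y-\theta_x$, then all constant shifts of the phase are symmetries.
Power counting suggests that weak terms of this type are harmless for $d\geq3$.
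\item[(iii)] If $g$ depends on the phase itself, as in $g_x=\sin N\theta_x$, then the continuous symmetry is lost and the phase may be pinned.
\end{itemize}
A phase with only $N$ possible values seems to force terms of type (iii).

For deterministic patterns, the elimination of undifferentiated phases is the idea behind the normal form of Scheel and Wu \cite{sw}.
They cut a Turing pattern into cells and describe each cell by a phase and a complement. In their coordinates, the leading nonlinear
terms of the phase equation contain discrete derivatives, and the continuous symmetry of the problem appears on the lattice as an
approximate discrete conservation law. Diffusive stability follows; see \cite{gs,sssu,adr} for related results on oscillations and wave trains.
As in \cite{sw}, we work with local phases and their differences. Our model has a local state, made of a phase and a complement, for which a discrete conservation
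law holds exactly even though the phase takes finitely many values. Terms of type (iii) are then absent from the outset.

We say that \eqref{e:gen} is a \emph{nearest-neighbor system with positive rates} if $c_x(u,s)$ depends on $u$ only through $x$ and its
$2d$ neighbors, and if $c_x(u,s)>0$ for all $x$, $u$, $s$. Let $\T=\R/2\pi\Z$ and $B_n=[-n,n]^d\cap\Z^d$.
Given a map $\theta:S\to\T$, we write $\theta_x=\theta(u_x)$.

\begin{theorem}[\textbf{stable wave trains}]\label{t:1}
Let $d\geq3$, $k\in\R^d$ and $\omega\in\R$. There exist a finite set $S$, a map $\theta:S\to\T$, a nearest-neighbor system with
positive rates, probability measures $(\mu_\alpha)_{\alpha\in\T}$ on $\Omega$, and a number $m\geq1/5$ with the following properties.
\begin{itemize}
\item[(i)] For all $t\geq0$, $y\in\Z^d$ and $f\in C(\Omega)$,
\[
\mu_\alpha P_t=\mu_{\alpha-\omega t},\qquad \mu_\alpha(f\circ\tau_y)=\mu_{\alpha+k\cdot y}(f).
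\]
\item[(ii)] We have $\mu_\alpha(\rme^{\rmi\theta_x})=m\,\rme^{\rmi(k\cdot x+\alpha)}$ for all $x$, and
\[
\frac1{|B_n|}\sum_{x\in B_n}\rme^{\rmi(\theta_x-k\cdot x)}\longrightarrow m\,\rme^{\rmi\alpha}\quad\text{in }L^2(\mu_\alpha)\text{ as }n\to\infty.
\]
\item[(iii)] If a probability measure $\mu'$ has the same marginal as $\mu_\alpha$ outside some finite set, then
$\mu'P_t(f)-\mu_{\alpha-\omega t}(f)\to0$ as $t\to\infty$, for every $f\in C(\Omega)$.
\end{itemize}
In particular, $k=0$ and $\omega\neq0$ give a translation-invariant periodic law with minimal period $2\pi/|\omega|$.
\end{theorem}

When $\omega=0$, our measures are stationary patterns whose wavelength need not be commensurate with the lattice. This bears on a second
question, the existence of non-periodic long-range order in equilibrium. Such order was obtained in three dimensions for summable
interactions by van Enter and Mi\c{e}kisz \cite{em}, and for exponentially decaying interactions in \cite{emz}. A four-dimensional example
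of finite range, based on fault-tolerant cellular automata, has been announced by S.~Taati. We are not aware of an earlier example of finite range
with finitely many states in three dimensions.

\begin{theorem}[\textbf{quasi-periodic Gibbs measures}]\label{t:2}
Let $d\geq3$. There exist a finite set $S$, a map $\theta:S\to\T$, a real-valued, translation-invariant nearest-neighbor pair interaction,
a number $\beta_0$, and a vector $k$ with $k\cdot y\notin2\pi\Z$ for all $y\in\Z^d\setminus\{0\}$, such that the following holds.
At every inverse temperature $\beta\geq\beta_0$ there is a weakly continuous family $(\mu_\alpha)_{\alpha\in\T}$ of Gibbs measures with
$\mu_\alpha(f\circ\tau_y)=\mu_{\alpha+k\cdot y}(f)$, which satisfies Theorem \ref{t:1}(ii) for some $m\geq1/5$.
In particular, each $\mu_\alpha$ is singular with respect to all of its nontrivial translates.
\end{theorem}

\begin{remark}
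The models are specially designed and $S$ is large. We do not prove that the oscillation persists under general perturbations of the
rates, and the conjecture of \cite{ms} for the standard clock model is not settled here. Nor do we treat $d=2$, or give a rate in (iii).
The order in Theorem \ref{t:2} is entropic. The Hamiltonian has periodic ground states, so the theorem does not concern the stability of
non-periodic ground states.
\end{remark}

The proof has three ingredients. The first is the choice of coordinates. Our Gibbs weights are trigonometric polynomials of bounded
degree in each phase. As a result the circle acts on the Gibbs measures of the finite model, although it does not act on configurations.
The agreement of discrete and continuous spins for truncated weights is familiar from loop models \cite{dmns}.

The second is a realization of this action by a Markov process. Differentiation of such polynomials is a finite matrix,
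so the action is generated by single-site jumps with rates of both signs. Adding a fast heat bath makes all rates positive and leaves
Gibbs measures unchanged. The combination of a rotation with a reversible dynamics follows \cite{ms,jk}.

The third is long-range order, which makes the action nontrivial. The complement places the truncation at the sites rather than on the edges.
This keeps the infrared bound of Fr\"ohlich, Simon and Spencer \cite{fss,fils} available, in the version for signed single-site weights
used by Salmhofer and Seiler \cite{ss} and, for path models, by Lees and Taggi \cite{lt,taggi}.

Section \ref{s:nf} defines the model and reduces its dynamics on Gibbs measures to a rigid rotation. Section \ref{s:fourier} bounds
fluctuations in Fourier space, and Section \ref{s:phys} turns that bound into long-range order. Section \ref{s:stab} treats stability and
proves both theorems. Three technical arguments are collected in the appendix.

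\paragraph{Notation} The following conventions are used below.
\begin{itemize}
\item $\mathcal E=\{\pm e_1,\dots,\pm e_d\}$ is the set of unit lattice vectors. The letters $\Lambda$, $\Lambda'$ denote finite subsets of $\Z^d$.
\item $(a)_n=a(a-1)\cdots(a-n+1)$, with $(a)_0=1$.
\item A function \emph{has degree at most $M$} in a phase $\theta$ if it is a linear combination of $\rme^{\rmi l\theta}$, $|l|\leq M$,
when the other variables are fixed.
\item A function on $\Omega$ is \emph{local} if it depends on finitely many sites, and $\nabla_{x,s}f(u)=f(u^{x,s})-f(u)$.
\end{itemize}

\section{Normal form}\label{s:nf}

Consider first one phase $\theta$, coupled to a neighbor $\theta'$ by the weight $2+\cos(\theta-\theta')$. The average of this weight
over three equally spaced values of $\theta$ does not depend on $\theta'$. The grid therefore exerts no force on the neighbor.
For the XY weight $\rme^{\cos(\theta-\theta')}$, the average over $N$ equally spaced values always contains a term $\cos N\theta'$.
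We want a model that has the first property at every site and is otherwise close to the XY model.

We introduce the weights in Section \ref{ss:weights}, construct the circle action in Section \ref{ss:gibbs}, and define the rates in
Section \ref{ss:rates}.

\subsection{Lattice system: local phases and the conservation law}\label{ss:weights}

Fix $d\geq3$, $k\in\R^d$, an activity $\kappa\in[1,2]$, and
\[
M=32d,\qquad N=2M+1,\qquad \T_N=\{2\pi a/N\mid a=0,\dots,N-1\}\subset\T .
\]
The state at $x$ is $u_x=(\theta_x,j_x)\in S:=\T_N\times\mathcal J$, where
\[
\mathcal J=\Big\{j\in\N_0^{\mathcal E}\ \Big|\ \sum_{e\in\mathcal E}j(e)=M\Big\},\qquad
p(j)=\frac{M!}{\prod_e j(e)!}\,(2d)^{-M}.
\]
One may think of $M$ arms at each site, of which $j_x(e)$ point in the direction $e$. Arms that point at each other may form pairs, with weight
\begin{equation}\label{e:K}
K(a,b;\varphi)=\sum_{n=0}^{\min(a,b)}\frac{(a)_n(b)_n}{n!}\left(\frac{\kappa(1+\cos\varphi)}{256}\right)^n\ \geq1 .
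\end{equation}
The weight of the edge $\{x,x+e\}$ is
\[
K_{x,e}(u)=K\big(j_x(e),\,j_{x+e}(-e);\,\theta_{x+e}-\theta_x-k\cdot e\big).
\]
It does not depend on the orientation of the edge. We set
\[
W^k_\Lambda(u)=\prod_{x\in\Lambda}p(j_x)\prod_{\{x,x+e\}\cap\Lambda\neq\emptyset}K_{x,e}(u),
\]
where each edge is counted once. These formulas make sense, and are positive, for arbitrary phases in $\T$.
On such extended configurations we define, for $q\in\R^d$ and $\alpha\in\T$,
\[
(\Sigma_{q,\alpha}u)_x=(\theta_x+q\cdot x+\alpha,\,j_x).
\]
We also need the kernel
\[
D(\varphi)=\frac1N\sum_{|l|\leq M}\rmi l\,\rme^{\rmi l\varphi}.
\]
It is real and odd, $|D|\leq M$, and $\sum_{\varphi\in\T_N}D(\varphi)=0$.

\begin{lemma}\label{l:cons}
The following hold.
\begin{itemize}
\item[(i)] $W_\Lambda^{k+q}\circ\Sigma_{q,\alpha}=W_\Lambda^k$.
\item[(ii)] $W^k_\Lambda$ has degree at most $M$ in $\theta_x$, for each $x\in\Lambda$.
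\item[(iii)] If $F$ has degree less than $N$, then $\frac1N\sum_{\theta\in\T_N}F(\theta)=\int_\T F\,\frac{\rmd\theta}{2\pi}$.
If $F$ has degree at most $M$, then $F$ is determined by its values on $\T_N$, and
\begin{equation}\label{e:D}
F'(\theta)=\sum_{\vartheta\in\T_N}D(\theta-\vartheta)F(\vartheta).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) holds because phases enter only through differences. For (ii), expand each $K_{x,e}$ into the modes
$\rme^{\rmi I(x,e)(\theta_{x+e}-\theta_x)}$, and set $I(x+e,-e)=-I(x,e)$. By \eqref{e:K}, only integers with
$|I(x,e)|\leq\min(j_x(e),j_{x+e}(-e))$ occur. In the resulting expansion of $W^k_\Lambda$, the phase $\theta_x$ appears through the factor
$\rme^{-\rmi\theta_x\dv I(x)}$, where
\begin{equation}\label{e:div}
\dv I(x)=\sum_{e\in\mathcal E}I(x,e),\qquad |\dv I(x)|\leq\sum_{e\in\mathcal E}j_x(e)=M .
\end{equation}
For (iii), the average of $\rme^{\rmi l\theta}$ over $\T_N$ is one if $l\in N\Z$ and zero otherwise. This gives the first claim.
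If $F$ has degree at most $M$, then $F\rme^{-\rmi l\theta}$ has degree less than $N$ for $|l|\leq M$. The Fourier coefficients of $F$
are therefore $\frac1N\sum_{\vartheta\in\T_N}F(\vartheta)\rme^{-\rmi l\vartheta}$, and the other claims follow.
\end{proof}

\begin{remark}
Summation over $\theta_x\in\T_N$ retains the currents $I$ with $\dv I(x)\in N\Z$. The currents with $\dv I(x)\neq0$ are the pinning terms.
By \eqref{e:div} there are none, so the discrete conservation law $\dv I=0$ holds exactly, as it would for a continuous phase.
\end{remark}

\subsection{Gibbs measures: interpolation and phase shifts}\label{ss:gibbs}

Let $\mathscr G_k$ be the set of Gibbs measures. These are the probability measures on $\Omega$ under which, for every $\Lambda$,
the conditional law of $u_\Lambda$ given $u_{\Lambda^c}$ is proportional to $W^k_\Lambda$. We describe them by densities that are defined
for all real phases.

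\begin{definition}
The set $\mathscr R_k$ consists of the families $\rho=(\rho_\Lambda)$ of positive functions on $(\T\times\mathcal J)^\Lambda$, of degree at most
$M$ in each phase, with $\rho_\emptyset=1$ and the following properties.
\begin{itemize}
\item[(a)] For $x\notin\Lambda$, we have $\sum_{j_x}\int_\T\rho_{\Lambda\cup\{x\}}\frac{\rmd\theta_x}{2\pi}=\rho_\Lambda$.
\item[(b)] If $\Lambda$ contains $\Lambda'$ and all its neighbors, then $\rho_\Lambda/W^k_{\Lambda'}$ does not depend on $u_{\Lambda'}$.
\end{itemize}
\end{definition}

\begin{proposition}[\textbf{circle action}]\label{p:action}
The formula
\begin{equation}\label{e:sample}
\mu(u_\Lambda)=N^{-|\Lambda|}\rho_\Lambda(u_\Lambda),\qquad u_\Lambda\in S^\Lambda,
\end{equation}
for the finite marginals defines an affine bijection between $\mathscr R_k$ and $\mathscr G_k$.
The maps $\rho_\Lambda\mapsto\rho_\Lambda\circ\Sigma_{q,\alpha}^{-1}$ induce affine bijections
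$R_{q,\alpha}:\mathscr G_k\to\mathscr G_{k+q}$, with $R_{q,\alpha}R_{q',\alpha'}=R_{q+q',\alpha+\alpha'}$. For all $x,y$,
\begin{equation}\label{e:mom}
\begin{aligned}
(R_{q,\alpha}\mu)(\rme^{\rmi\theta_x})&=\rme^{\rmi(q\cdot x+\alpha)}\mu(\rme^{\rmi\theta_x}),\\
(R_{q,\alpha}\mu)(\rme^{\rmi(\theta_x-\theta_y)})&=\rme^{\rmi q\cdot(x-y)}\mu(\rme^{\rmi(\theta_x-\theta_y)}).
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
Let $\rho\in\mathscr R_k$. By (a) and Lemma \ref{l:cons}(iii), the marginals \eqref{e:sample} are consistent and define a probability measure $\mu$.
By (b), the conditional law of $u_{\Lambda'}$ given $u_{\Lambda\setminus\Lambda'}$ is proportional to $W^k_{\Lambda'}$ for all large $\Lambda$.
Letting $\Lambda$ increase to $\Z^d$, we obtain $\mu\in\mathscr G_k$. The map $\rho\mapsto\mu$ is affine. It is injective by
Lemma \ref{l:cons}(iii), applied to one phase at a time.

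Conversely, let $\mu\in\mathscr G_k$. For $u_\Lambda\in(\T\times\mathcal J)^\Lambda$, define
\[
\rho_\Lambda(u_\Lambda)=\int_\Omega\frac{W^k_\Lambda(u_\Lambda v_{\Lambda^c})}
{N^{-|\Lambda|}\sum_{w\in S^\Lambda}W^k_\Lambda(w\,v_{\Lambda^c})}\,\mu(\rmd v).
\]
This function is positive, and it has degree at most $M$ in each phase by Lemma \ref{l:cons}(ii). The Gibbs property gives \eqref{e:sample}.
In (b), the factor $W^k_{\Lambda'}$ does not involve $v$, and it contains every factor of $W^k_\Lambda$ that involves $u_{\Lambda'}$.
Hence (b) holds. In (a), the integral equals the average over $\T_N$. The two sides thus agree on $S^\Lambda$, by consistency of the marginals of $\mu$.
Both have degree at most $M$ in each phase, so they agree everywhere. This proves surjectivity.

Shifting phases preserves positivity, degrees and (a). By Lemma \ref{l:cons}(i), it turns (b) for $k$ into (b) for $k+q$.
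This defines $R_{q,\alpha}$, and the group law is clear. Finally, $\rme^{\rmi\theta_x}\rho_{\{x\}}$ and
$\rme^{\rmi(\theta_x-\theta_y)}\rho_{\{x,y\}}$ have degree at most $M+1<N$ in each phase. The sums in \eqref{e:mom} may therefore be replaced by
integrals, and a change of variables gives the claim.
\end{proof}

\subsection{Dynamics: heat bath and rotation}\label{ss:rates}

Let
\[
\gamma_x(s\mid u)=\frac{W^k_{\{x\}}(u^{x,s})}{\sum_{s'\in S}W^k_{\{x\}}(u^{x,s'})},\qquad \gamma_*=\min_{u,s}\gamma_0(s\mid u)>0 .
\]
For $\omega\in\R$ and $s=(\vartheta,j)\in S$, we define
\begin{equation}\label{e:rates}
c_x(u,s)=\frac{1+M|\omega|}{\gamma_*}\,\gamma_x(s\mid u)+\omega\,D(\vartheta-\theta_x)\,\mathbf 1_{\{j=j_x\}} .
\end{equation}
Since $|D|\leq M$, we have $c_x(u,s)\geq1$. Thus \eqref{e:rates} is a nearest-neighbor system with positive rates.

\begin{proposition}[\textbf{rigid rotation}]\label{p:rot}
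For every $\mu\in\mathscr G_k$ and $t\geq0$, we have $\mu P_t=R_{0,-\omega t}\,\mu$.
\end{proposition}

\begin{proof}
Let $\nu_t=R_{0,-\omega t}\mu$, and let $f$ depend on the sites in $\Lambda$. Then
\[
\nu_t(f)=N^{-|\Lambda|}\sum_{u\in S^\Lambda}f(u)\,\rho_\Lambda(\Sigma_{0,\omega t}u).
\]
We differentiate and apply \eqref{e:D} in each phase. Writing $u^{x,\vartheta}$ for $u$ with $\theta_x$ replaced by $\vartheta$, we obtain
\[
\frac{\rmd}{\rmd t}\nu_t(f)
=\omega\sum_{x\in\Lambda}\sum_{u\in S^\Lambda}\sum_{\vartheta\in\T_N}f(u)\,D(\theta_x-\vartheta)\,\nu_t(u^{x,\vartheta}).
\]
Exchange the names of $\theta_x$ and $\vartheta$, and use that $D$ sums to zero. This gives
\[
\frac{\rmd}{\rmd t}\nu_t(f)=\omega\sum_{x\in\Lambda}\int_\Omega\sum_{\vartheta\in\T_N}D(\vartheta-\theta_x)\big(f(u^{x,\vartheta})-f(u)\big)\,\nu_t(\rmd u).
\]
The right-hand side is the contribution of the second term of \eqref{e:rates} to $\nu_t(\mathscr Lf)$. The first term contributes nothing,
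because $\gamma_x(\cdot\mid u)$ is the conditional law of $u_x$ under the Gibbs measure $\nu_t$. Hence
$\frac{\rmd}{\rmd t}\nu_t(f)=\nu_t(\mathscr Lf)$ for local $f$, and Lemma \ref{l:forward} yields $\nu_t=\mu P_t$.
\end{proof}

It remains to find a Gibbs measure that is not fixed by the rotation. By Proposition \ref{p:action}, we may take $k=0$ for this purpose.

\section{Fourier estimates on the torus}\label{s:fourier}

For the linear equation \eqref{e:phase} with $g=0$, the Fourier mode $\xi\neq0$ relaxes at the rate
\[
\varepsilon(\xi)=2\sum_{i=1}^d(1-\cos\xi_i)
\]
and has stationary variance $1/\varepsilon(\xi)$. In this section we show that a suitable correlation function of our model is bounded by
the same quantity. We first sum out the complements, and then write the result as an exponential in formal spins.

Let $k=0$, let $L\geq4$ be even, and let $V=L^d$. On the torus $\Z^d_L=(\Z/L\Z)^d$, consider the probability measure $\mu_L$ proportional to
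the product of all site weights $p(j_x)$ and all edge weights $K_{x,e}$. We denote edges by $b=\{x,y\}$. Given integers $n_b\geq0$, we put
$n_x=\sum_{b\ni x}n_b$. We also set $U(n)=(M)_n/M^n$, so that $U(n)=0$ for $n>M$ and
\begin{equation}\label{e:U}
U(n+1)=(1-n/M)\,U(n),\qquad n\geq0 .
\end{equation}

\begin{lemma}\label{l:bond}
The phases have the same law under $\mu_L$ as under the probability measure on pairs $(\theta,n)$ with weights
\begin{equation}\label{e:bond}
\prod_{b=\{x,y\}}\frac{\big(\kappa(1+\cos(\theta_x-\theta_y))\big)^{n_b}}{n_b!}\ \prod_xU(n_x).
\end{equation}
\end{lemma}

\begin{proof}
Differentiating the identity $\sum_jp(j)\prod_et_e^{j(e)}=(\sum_et_e/2d)^M$ at $t_e=1$, we find
\[
\sum_{j\in\mathcal J}p(j)\prod_{e}(j(e))_{n_e}=(M)_n(2d)^{-n}=16^n\,U(n),\qquad n=\sum_en_e .
\]
Expand every edge weight as in \eqref{e:K} and sum over each $j_x$. An edge $b$ receives a factor $16^{n_b}$ from each endpoint,
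and these cancel the factor $256^{-n_b}$.
\end{proof}

We write $\langle\cdot\rangle$ for the expectation with respect to \eqref{e:bond}, and $Z$ for the sum of the weights.

Let $\mathscr A$ be the algebra of polynomials in commuting variables $z_x$, $x\in\Z_L^d$, subject to $z_x^{M+1}=0$, whose coefficients are
real functions of the phases $\theta_x\in\T_N$. It has finite dimension. Define a linear functional on $\mathscr A$ by
\[
\mathscr I\Big[F(\theta)\prod_xz_x^{n_x}\Big]=\prod_xU(n_x)\sum_\theta F(\theta).
\]
No positivity of $\mathscr I$ is claimed or needed. We introduce
\[
\sigma_x=z_x\,(1,\cos\theta_x,\sin\theta_x)\in\mathscr A^3,\qquad \phi_x=z_x\cos\theta_x,\qquad
H=\kappa\sum_{\{x,y\}}\sigma_x\cdot\sigma_y .
\]
Since $\sigma_x\cdot\sigma_y=z_xz_y(1+\cos(\theta_x-\theta_y))$, expansion of the exponential gives $\mathscr I[\rme^H]=Z$. Set
\[
G(x-y)=Z^{-1}\mathscr I[\phi_x\phi_y\,\rme^H],\qquad \widehat G(\xi)=\sum_xG(x)\,\rme^{-\rmi\xi\cdot x},\quad \xi\in\tfrac{2\pi}L\Z^d_L .
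\]
The function $G$ is real and even, so $\widehat G$ is real.

\begin{proposition}[\textbf{infrared bound}]\label{p:ir}
For all $\xi\neq0$, we have $\widehat G(\xi)\leq\dfrac1{\kappa\,\varepsilon(\xi)}$.
\end{proposition}

\begin{proof}
For $h:\Z_L^d\to\R$, let
\begin{equation}\label{e:Zh}
Z(h)=\exp\Big(-\frac\kappa2\sum_{\{x,y\}}(h_x-h_y)^2\Big)\,
\mathscr I\Big[\exp\Big(H-\kappa\sum_{\{x,y\}}(\phi_x-\phi_y)(h_x-h_y)\Big)\Big].
\end{equation}
Lemma \ref{l:gd} in the appendix shows that $Z(h)\leq Z(0)=Z$. The second derivative of $r\mapsto Z(rh)$ at $r=0$ is therefore nonpositive.
After a summation by parts, this reads
\[
\kappa^2\sum_{x,y}G(x-y)(\Delta h)_x(\Delta h)_y\leq-\kappa\sum_xh_x(\Delta h)_x .
\]
Choose $h_x=\cos(\xi\cdot x)$. This is an eigenvector of $-\Delta$ with eigenvalue $\varepsilon(\xi)>0$, and of convolution by $G$ with eigenvalue
$\widehat G(\xi)$. Hence $\kappa^2\varepsilon(\xi)^2\widehat G(\xi)\leq\kappa\,\varepsilon(\xi)$.
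\end{proof}

\section{Long-range order in physical space}\label{s:phys}

By Fourier inversion, the values $\widehat G(\xi)$ average to $G(0)$. Proposition \ref{p:ir} limits the share of the modes $\xi\neq0$,
so a large value of $G(0)$ forces a macroscopic zero mode. We bound $G(0)$ from below, compare $G$ with the correlation of the phases, and pass to
infinite volume.

\begin{lemma}\label{l:G}
We have $2G(0)\geq0.55$, and $2G(x)\leq\langle\cos(\theta_0-\theta_x)\rangle$ for all $x$.
\end{lemma}

\begin{proof}
Multiplication by $z_x$ raises the argument of $U$ at $x$ by one. Moreover, the weights \eqref{e:bond} are invariant under adding $2\pi/N$ to all phases,
so that $\cos(\theta_0+\theta_x)$ times any function of $n$ has mean zero. Together with \eqref{e:U}, this gives
\begin{align}
2G(x)&=\big\langle\cos(\theta_0-\theta_x)\,(1-n_0/M)(1-n_x/M)\big\rangle,\qquad x\neq0,\label{e:Gx}\\
2G(0)&=\langle Q(n_0)\rangle,\qquad Q(n)=\Big(1-\frac nM\Big)\Big(1-\frac{n+1}M\Big).\label{e:G0}
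\end{align}
Shifting the summation index $n_b$ in \eqref{e:bond} by one, we find for $b=\{x,y\}$ that
\[
\langle n_b\rangle=\kappa\,\big\langle(1+\cos(\theta_x-\theta_y))(1-n_x/M)(1-n_y/M)\big\rangle\leq2\kappa\leq4 .
\]
Thus $\langle n_0\rangle\leq8d=M/4$. The quadratic $Q$ is convex, and it decreases on $[0,M/4]$. By Jensen's inequality and $M\geq96$,
\[
2G(0)\geq Q(M/4)\geq\tfrac34\big(\tfrac34-\tfrac1{96}\big)>0.55 .
\]

For $x=0$, the second claim follows from $Q\leq1$ on $[0,M]$. For $x\neq0$, fix $n$ and expand
\[
\cos(\theta_0-\theta_x)\prod_{b=\{y,y'\}}\big(1+\cos(\theta_y-\theta_{y'})\big)^{n_b}
\]
into exponentials. All coefficients are nonnegative, and the sum of each exponential over the phases is $0$ or $N^V$.
The sum of this expression over $\theta$ is therefore nonnegative for every $n$. The remaining factors in \eqref{e:Gx} lie in $[0,1]$
whenever the weight of $n$ is nonzero. Dropping them can only increase the expectation.
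\end{proof}

\begin{proposition}[\textbf{ordered state}]\label{p:order}
For every $\kappa\in[1,2]$ there is a translation-ergodic $\pi_*\in\mathscr G_0$ with $|\pi_*(\rme^{\rmi\theta_0})|\geq1/5$.
\end{proposition}

\begin{proof}
Let $A_n=|B_n|^{-1}\sum_{x\in B_n}\rme^{\rmi\theta_x}$. On the torus, $V^{-1}\sum_x\rme^{\rmi\theta_x}$ is the average of the translates of $A_n$.
Convexity, Lemmas \ref{l:bond} and \ref{l:G}, and Proposition \ref{p:ir} give
\begin{align*}
\mu_L(|A_n|^2)\geq\frac1V\sum_x\langle\cos(\theta_0-\theta_x)\rangle\geq\frac2V\widehat G(0)
&=2G(0)-\frac2V\sum_{\xi\neq0}\widehat G(\xi)\\
&\geq0.55-\frac2V\sum_{\xi\neq0}\frac1{\varepsilon(\xi)} .
\end{align*}
Since $\varepsilon(\xi)$ is comparable to $|\xi|^2$ on $[-\pi,\pi]^d$ and $d\geq3$, the last term converges as $L\to\infty$ to
\[
\frac1{(2\pi)^d}\int_{[-\pi,\pi]^d}\frac{2\,\rmd\xi}{\varepsilon(\xi)}
\leq\frac1{\pi^3}\int_{[0,\pi]^3}\frac{\rmd\xi}{3-\cos\xi_1-\cos\xi_2-\cos\xi_3}=0.50546\ldots
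\]
The value is Watson's \cite{watson}.

Let $\bar\mu$ be a weak limit point of the periodic extensions of the $\mu_L$. It is translation invariant.
It belongs to $\mathscr G_0$, because the conditional probabilities in a fixed $\Lambda$ are given by the same local functions for all large $L$.
We have shown that $\bar\mu(|A_n|^2)\geq0.044$ for all $n$.

A translation-invariant Gibbs measure is a mixture of ergodic Gibbs measures \cite[Thm.~14.17]{georgii}. For each ergodic component $\nu$, the mean ergodic
theorem gives $\nu(|A_n|^2)\to|\nu(\rme^{\rmi\theta_0})|^2$. By dominated convergence, the average of $|\nu(\rme^{\rmi\theta_0})|^2$ over the components
is at least $0.044>1/25$. One of them therefore has the required property.
\end{proof}

\section{Stability and proofs of the main theorems}\label{s:stab}

We first show that a rotating extremal state forgets bounded changes of its density. The argument is the usual dissipation of variance,
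applied over one period. We then assemble the proofs.

We use two facts from \cite[Thm.~7.7, Prop.~7.25, Thm.~7.26]{georgii}. The extreme points of $\mathscr G_k$ are the Gibbs measures that are trivial on the
tail $\sigma$-field $\mathcal T$. Moreover, for $\mu\in\mathscr G_k$, the conditional law $\mu(\cdot\mid\mathcal T)$ has a version $v\mapsto\nu^v$ whose values
are almost surely extreme points of $\mathscr G_k$.

\begin{lemma}\label{l:stab}
Let $\nu$ be an extreme point of $\mathscr G_k$, let $\varrho$ be bounded and measurable, and let $f\in C(\Omega)$. Then
$\nu(\varrho\,P_tf)-\nu(\varrho)\,\nu(P_tf)\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Let $T=2\pi/|\omega|$, or $T=1$ if $\omega=0$. By Propositions \ref{p:action} and \ref{p:rot}, the measures $\nu_r=\nu P_r$ are extreme points of
$\mathscr G_k$, and $\nu_T=\nu$. By Jensen's inequality, $P_t$ extends to a contraction from $L^2(\nu_{r+t})$ to $L^2(\nu_r)$.

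Since $\gamma_x\geq\gamma_*$, each $\nabla_{x,s}$ is bounded on $L^2(\nu_r)$. If $\nabla_{x,s}g=0$ in $L^2(\nu_r)$ for all $x$ and $s$, then $g$ agrees almost
everywhere with a function of $u_{\Lambda^c}$, for every $\Lambda$. It then agrees with a tail-measurable function, and is constant.

Assume first that $f$ is real and belongs to the space $\mathscr D$ of Section \ref{ss:forward}. Put $f_n=P_{nT}f$.
Lemma \ref{l:forward} and $c_x\geq1$ give
\[
\int_0^T\sum_{x,s}\|\nabla_{x,s}P_{T-r}f_n\|^2_{L^2(\nu_r)}\,\rmd r\leq\nu(f_n^2)-\nu(f_{n+1}^2).
\]
The right-hand side is summable in $n$ and so tends to zero. From any subsequence of $(f_n)$, extract a further subsequence $f_{n_i}$ that converges
weakly in $L^2(\nu)$ to some $g$. Then $\nabla_{x,s}P_{T-r}f_{n_i}$ converges weakly to $\nabla_{x,s}P_{T-r}g$ in $L^2(\nu_r)$.
By Fatou's lemma and weak lower semicontinuity of the norm, there is an $r$ with $\nabla_{x,s}P_{T-r}g=0$ for all $x$ and $s$.
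Hence $P_{T-r}g$ is constant, and so is $P_Tg=P_rP_{T-r}g$. The constant is $\nu(g)=\nu(f)$. Thus $f_{n_i+1}$ converges weakly to $\nu(f)$.
As the subsequence was arbitrary, the whole sequence $f_n$ converges weakly to $\nu(f)$.

The functionals $f\mapsto\nu(\varrho P_{nT}f)-\nu(\varrho)\nu(f)$ are uniformly bounded on $C(\Omega)$, and they tend to zero on the dense subspace $\mathscr D$.
They therefore tend to zero uniformly on the compact set $\{P_rf\mid0\leq r\leq T\}$, for any $f\in C(\Omega)$.
Since $\nu(P_{nT+r}f)=\nu(P_rf)$, this is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1}]
Take $\kappa=1$ and the rates \eqref{e:rates}. With $\pi_*$ from Proposition \ref{p:order}, write $\pi_*(\rme^{\rmi\theta_0})=m\rme^{\rmi\alpha_0}$, $m\geq1/5$, and define
\begin{equation}\label{e:mu}
\mu_\alpha=R_{k,\alpha-\alpha_0}\,\pi_*\in\mathscr G_k .
\end{equation}
The first identity in (i) follows from Proposition \ref{p:rot} and the group law. The densities of $\pi_*$ are translation invariant, since they are determined by $\pi_*$.
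The law of $\tau_yu$ under $\mu_\alpha$ is thus obtained from these densities by the phase shift $k\cdot(x+y)+\alpha-\alpha_0$ at each site $x$.
It equals $\mu_{\alpha+k\cdot y}$, which is the second identity.

The first claim in (ii) follows from \eqref{e:mom}. By \eqref{e:mom} again, the average in (ii) has mean $m\rme^{\rmi\alpha}$, and its squared $L^2(\mu_\alpha)$-norm
equals $\pi_*(|A_n|^2)$. This tends to $m^2$ by ergodicity, so the variance tends to zero.

For (iii), suppose that $\mu'$ and $\mu_\alpha$ have the same marginal outside $\Lambda$. Under $\mu_\alpha$, the conditional probabilities of $u_\Lambda$
given $u_{\Lambda^c}$ are bounded below. Hence $\mu'=\varrho\mu_\alpha$ with $\varrho$ bounded, and the conditional expectation of $\varrho$ given $u_{\Lambda^c}$ is one.
Let $\nu^v$ be the version of $\mu_\alpha(\cdot\mid\mathcal T)$ described above. Then $\nu^v(\varrho)=1$ almost surely, and
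\[
\mu'P_t(f)-\mu_\alpha P_t(f)=\int_\Omega\big(\nu^v(\varrho P_tf)-\nu^v(\varrho)\nu^v(P_tf)\big)\,\mu_\alpha(\rmd v).
\]
This tends to zero by Lemma \ref{l:stab} and dominated convergence.
\end{proof}

A change of temperature replaces a weight by a power of itself, and so destroys the bound on the degree. To prove Theorem \ref{t:2}, we
store the weights in the multiplicities of auxiliary labels, so that the temperature only changes $\kappa$. The encoding of rational weights
by multiplicities is familiar from subshifts of finite type \cite{haggstrom}.

\begin{proof}[Proof of Theorem \ref{t:2}]
Lemma \ref{l:rat} in the appendix provides a wave vector $k$, a finite set $\mathsf P\subset\T$ with positive rational weights $w$,
integers $A$, $C_0$, $\ell_0$, and integer-valued functions $E$. Let $\beta\geq\beta_0:=\log(A+2)$, and put
\[
\zeta=\rme^\beta,\qquad \kappa=\frac{2(\zeta-1)}{\zeta+A}\in[1,2].
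\]

Let $\rho^\alpha\in\mathscr R_k$ be the densities of the measure \eqref{e:mu} for this $\kappa$. The weights $w$ integrate functions of degree at most $M+1$ exactly.
Hence the numbers $\rho^\alpha_\Lambda(u)\prod_{x\in\Lambda}w(\theta_x)$ are the marginals of a probability measure $\tilde\mu_\alpha$ on $(\mathsf P\times\mathcal J)^{\Z^d}$.
For the same reason, $\rme^{\rmi\theta_x}$ and $\rme^{\rmi(\theta_x-\theta_y)}$ have the same expectations under $\tilde\mu_\alpha$ as under \eqref{e:mu}.
The family $\tilde\mu_\alpha$ is weakly continuous, and it inherits the translation identity and property (ii) of Theorem \ref{t:1}.

Choose a finite set $S_0$ and a map $S_0\to\mathsf P\times\mathcal J$ whose fibers have sizes proportional to the rational numbers $w(\theta)p(j)$.
Let $S=S_0\times\{1,\dots,\ell_0\}^d$, and call the last $d$ coordinates at $x$ the labels $\ell_{x,i}$. The edge $\{x,x+e_i\}$ is given the energy $-E_{x,i}$, where
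\[
E_{x,i}=E\big(\ell_{x,i};\,j_x(e_i),\,j_{x+e_i}(-e_i),\,\theta_{x+e_i}-\theta_x-k_i\big).
\]
This is a real-valued, translation-invariant nearest-neighbor interaction, and it does not depend on $\beta$.

We lift $\tilde\mu_\alpha$ to $S^{\Z^d}$. Given the phases and complements, choose the elements of the fibers uniformly, and choose each label $\ell_{x,i}$ with probability
\[
\frac{\zeta^{E_{x,i}}}{C_0(\zeta+A)^M K_{x,e_i}},
\]
all independently. These probabilities sum to one by \eqref{e:labels}.

Now fix $\Lambda'$. Consider the probability of prescribed $S_0$-states in a large box and prescribed labels on all edges of that box.
By property (b), it depends on the states in $\Lambda'$ only through the product of $K_{x,e_i}\cdot\zeta^{E_{x,i}}/K_{x,e_i}=\rme^{\beta E_{x,i}}$ over the edges that meet $\Lambda'$.
The site factors $w(\theta_x)p(j_x)$ cancel against the sizes of the fibers. The lift is therefore a Gibbs measure at inverse temperature $\beta$.
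The lifting is local and commutes with translations, so it preserves the properties of $\tilde\mu_\alpha$ listed above.

Finally, by property (ii), the measures with distinct $\alpha$ are mutually singular. Since $k\cdot y\notin2\pi\Z$ for $y\neq0$, the last assertion follows.
\end{proof}

\section{Appendix}

\subsection{The forward equation}\label{ss:forward}

For $f\in C(\Omega)$, let $\delta_f(x)=\sup_{u,s}|\nabla_{x,s}f(u)|$, and let $\mathscr D$ be the space of those $f$ with $\sum_x\delta_f(x)<\infty$.
It is an algebra that contains the local functions, and $\|\mathscr Lf\|_\infty\leq C\sum_x\delta_f(x)$. For bounded rates of finite range,
\cite[Thm.~I.3.9]{liggett} states that the closure of $\mathscr L|_{\mathscr D}$ generates a Markov semigroup $P_t$ on $C(\Omega)$, and that
$\sum_x\delta_{P_tf}(x)\leq\rme^{Ct}\sum_x\delta_f(x)$.

\begin{lemma}\label{l:forward}
Let $(\nu_t)_{t\geq0}$ be probability measures with $\frac{\rmd}{\rmd t}\nu_t(f)=\nu_t(\mathscr Lf)$ for all local $f$. Then $\nu_t=\nu_0P_t$. Moreover,
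for real $f\in\mathscr D$,
\[
\nu_t(f^2)-\nu_0\big((P_tf)^2\big)=\int_0^t\sum_{x,s}\nu_r\Big(c_x(\cdot,s)\,(\nabla_{x,s}P_{t-r}f)^2\Big)\,\rmd r .
\]
\end{lemma}

\begin{proof}
The curve $\nu_t$ is weakly continuous, since local functions are dense. For $f\in\mathscr D$, fix $v\in\Omega$ and put $f_n(u)=f(u_{B_n}v_{B_n^c})$.
Then $\|f-f_n\|_\infty\to0$ and $\delta_{f-f_n}(x)\leq2\min(\delta_f(x),\|f-f_n\|_\infty)$. By dominated convergence, $\mathscr Lf_n\to\mathscr Lf$ uniformly.
The forward equation, in integrated and hence in differential form, extends to $\mathscr D$.

The function $F_r=P_{t-r}f$ belongs to $\mathscr D$ and is differentiable in $C(\Omega)$, with derivative $-\mathscr LF_r$. Therefore
\[
\frac{\rmd}{\rmd r}\nu_r(F_r)=0,\qquad \frac{\rmd}{\rmd r}\nu_r(F_r^2)=\nu_r\big(\mathscr L(F_r^2)-2F_r\mathscr LF_r\big).
\]
The first identity gives $\nu_t=\nu_0P_t$. In the second, the integrand equals $\sum_{x,s}c_x(\cdot,s)(\nabla_{x,s}F_r)^2$ and is bounded uniformly for $r\in[0,t]$.
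Integration in $r$ completes the proof.
\end{proof}

\subsection{Gaussian domination}

We give the reflection argument of \cite{fss,fils} in full, to make clear that it does not use positivity of $\mathscr I$.

\begin{lemma}\label{l:gd}
The function \eqref{e:Zh} satisfies $|Z(h)|\leq Z(0)$ for all real $h$.
\end{lemma}

\begin{proof}
Put $v_x=\sigma_x+(0,h_x,0)$, and write $|v|^2=v\cdot v\in\mathscr A$. Each site lies on $2d$ edges, so
\[
Z(h)=\mathscr I\Big[\exp\Big(-\frac\kappa2\sum_{\{x,y\}}|v_x-v_y|^2+d\kappa\sum_x|\sigma_x|^2\Big)\Big].
\]
Let $\iota$ be the reflection of the torus in a coordinate hyperplane through midpoints of edges. It exchanges two halves $\Lambda_\pm$.
The edges between them are $\{x,\iota x\}$, with $x$ in a subset $\partial$ of $\Lambda_+$. The functional $\mathscr I$ is the tensor product of functionals
$\mathscr I_\pm$ for the two halves, and $\iota$ identifies these.

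For a multi-index $\mathbf n\in\N_0^{\partial\times\{1,2,3\}}$, let $v^{\mathbf n}$ be the corresponding monomial in the components of the $v_x$, $x\in\partial$. Define the real number
\[
a_{\mathbf n}(h)=\mathscr I_+\Big[v^{\mathbf n}\exp\Big(-\frac\kappa2\sum_{\{x,y\}\subset\Lambda_+}|v_x-v_y|^2-\frac\kappa2\sum_{x\in\partial}|v_x|^2
+d\kappa\sum_{x\in\Lambda_+}|\sigma_x|^2\Big)\Big].
\]
It depends only on $h|_{\Lambda_+}$. The remaining factor in $Z(h)$ that couples the halves is $\exp(\kappa\sum_{x\in\partial}v_x\cdot v_{\iota x})$.
Its power series converges absolutely in the finite-dimensional algebra $\mathscr A$, and we obtain
\[
Z(h)=\sum_{\mathbf n}\frac{\kappa^{|\mathbf n|}}{\mathbf n!}\,a_{\mathbf n}(h)\,a_{\mathbf n}(h\circ\iota).
\]
Let $h^\pm$ be the $\iota$-symmetric function that agrees with $h$ on $\Lambda_\pm$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{e:cs}
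Z(h)^2\leq Z(h^+)\,Z(h^-).
\end{equation}

The $\phi_x$ are nilpotent. By \eqref{e:Zh}, $Z(h)$ is thus a Gaussian times a polynomial in the differences of $h$, and $|Z|$ attains its maximum.
Among the maximizers, choose $h$ with the smallest number $\mathcal N(h)$ of edges on which $h$ is not constant. If $\mathcal N(h)>0$, choose $\iota$ so that one such edge
joins the two halves. By \eqref{e:cs}, both $h^+$ and $h^-$ are maximizers. However, $\mathcal N(h^+)+\mathcal N(h^-)<2\mathcal N(h)$, which contradicts the choice of $h$.
So $h$ is constant, and the maximum is $Z(0)$.
\end{proof}

\subsection{Rational phases and integer multiplicities}

Here we write $K_\kappa$ for the function \eqref{e:K}, which is a polynomial in $\kappa$.

\begin{lemma}\label{l:rat}
There exist $k\in\R^d$, a finite set $\mathsf P\subset\T$ with positive rational weights $w(\theta)$, and positive integers $A$, $C_0$, $\ell_0$ with the following properties.
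\begin{itemize}
\item[(i)] $k\cdot y\notin2\pi\Z$ for all $y\in\Z^d\setminus\{0\}$.
\item[(ii)] $\sum_{\theta\in\mathsf P}w(\theta)F(\theta)=\int_\T F\frac{\rmd\theta}{2\pi}$ for all $F$ of degree at most $M+1$.
\item[(iii)] For all integers $0\leq a,b\leq M$ and all $\varphi=\theta'-\theta-k_i$ with $\theta,\theta'\in\mathsf P$ and $1\leq i\leq d$, there is a function
$E(\cdot\,;a,b,\varphi):\{1,\dots,\ell_0\}\to\{0,\dots,M\}$ such that, for all $\zeta\geq1$,
\begin{equation}\label{e:labels}
\sum_{\ell=1}^{\ell_0}\zeta^{E(\ell;a,b,\varphi)}=C_0\,(\zeta+A)^M\,K_{\kappa(\zeta)}(a,b;\varphi),\qquad \kappa(\zeta)=\frac{2(\zeta-1)}{\zeta+A}.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Choose Gaussian primes $\varpi_1,\dots,\varpi_d$ above distinct rational primes congruent to $1$ modulo $4$, and let $\rme^{\rmi k_i}=\varpi_i/\overline{\varpi}_i$.
Then $\cos k_i$ and $\sin k_i$ are rational, and (i) follows from unique factorization in $\Z[\rmi]$.

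For $2M+3$ distinct points, (ii) is an invertible square linear system for the weights, with coefficients $\cos l\theta$ and $\sin l\theta$.
For equally spaced points, the solution is $w=1/(2M+3)$. Move the points slightly, to angles with rational sine and cosine; such angles are dense.
The solution remains positive and becomes rational. This proves (ii), and it makes $\cos\varphi$ rational in (iii).

For each of the finitely many triples $(a,b,\varphi)$, we can now write
\[
\Pi(\zeta):=(\zeta+A)^MK_{\kappa(\zeta)}(a,b;\varphi)=\sum_{n=0}^M\lambda_n(\zeta-1)^n(\zeta+A)^{M-n},
\]
with rational $\lambda_n\geq0$ that do not depend on $A$, and $\lambda_0=1$. For $0\leq r\leq M$, the coefficient of $\zeta^r$ is a polynomial in $A$ of degree $M-r$,
with leading coefficient
\[
\sum_{n=0}^r\lambda_n\binom{M-n}{r-n}\geq\binom Mr>0 .
\]
For a large integer $A$, all coefficients of all the polynomials $\Pi$ are therefore positive rationals. Let $C_0$ be a common denominator.
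The coefficients of $C_0\Pi$ add up to $\ell_0:=C_0\Pi(1)=C_0(1+A)^M$, which is the same for every triple.
Define $E$ so that the number of labels with $E=r$ equals the coefficient of $\zeta^r$ in $C_0\Pi$. Then \eqref{e:labels} holds.
\end{proof}

\end{document}
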